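# Adaptation in Gaussian inverse regression: a necessary and sufficient condition for every loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of an arbitrary quantity from Gaussian observations under an arbitrary metric loss. Inverse problems in which both the image and the operator are observed in white noise are a special case. We determine which risks one estimator can attain simultaneously over a given family of classes. Up to constant factors in the risk and in the noise level, there are only two obstructions: a non-adaptive minimax risk, and Le Cam's bound for two composite hypotheses.

For nested convex classes and a linear target in any normed space, the two hypotheses reduce to two points, and the price of adaptation is a modulus of continuity. If the operator is noisy and ranges over a convex class of comparable operators, only the modulus of the known-operator problem enters. The proofs rest on a formula for the minimax error at confidence $1-e^{-t}$. Over a convex class it equals, up to universal constants, the minimax risk plus the modulus at $\sqrt t$ times the noise level.

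*AMS subject classifications:* 62G05, 62C20, 62G20.

*Keywords:* adaptive estimation, inverse problem, noisy operator, minimax quantile, modulus of continuity, Lepski's method, reverse hypercontractivity.

## 1 Introduction

An unknown element $f$ of a separable Hilbert space $H$ is mapped into a second such space $G$ by an unknown Hilbert–Schmidt operator $A$. The image and the operator are observed in independent Gaussian white noises,
$$
Af+\sqrt\nu\,\xi\qquad\text{and}\qquad A+\sqrt\sigma\,\Xi . \tag{1.1}
$$
This model was studied by Efromovich and Koltchinskii (2001) and Hoffmann and Reiss (2008), and with known singular functions by Cavalier and Hengartner (2005) and Johannes and Schwarz (2012). The last authors find the minimax rates over ellipsoids under weighted quadratic loss. They also give a sufficient condition for their data-driven estimator to attain these rates. When such a condition fails, one would like to know whether the estimator or the problem is at fault.

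The known answers vary. Adaptation is free over Sobolev ellipsoids under quadratic loss (Efromovich and Pinsker, 1984). It costs a logarithm at a point (Lepski, 1990; Brown and Low, 1996), for quadratic functionals (Efromovich and Low, 1996), and under quadratic loss in some severely ill-posed problems (Tsybakov, 2000). The search for a general criterion goes back to Lepski (1991); see Lepski (2022) for a survey. We give such a criterion for all Gaussian shift experiments.

Let $\Theta$ be any set and $m:\Theta\to\ell^2$ any map. We observe
$$
Y=m(\theta)+\varepsilon\xi,\qquad\theta\in\Theta, \tag{1.2}
$$
where $\xi$ is a sequence of independent standard normal variables and $\varepsilon>0$ is known. The law of $Y$ is denoted by $P_{\theta,\varepsilon}$. The target $\tau(\theta)$ lies in a separable pseudo-metric space $(E,d)$. Model (1.1) is the case $\varepsilon=1$, $m(f,A)=(Af/\sqrt\nu,A/\sqrt\sigma)$ and $\tau(f,A)=f$. Estimators and tests may be randomized.

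For $t\ge1$, the *minimax quantile* $Q_\varepsilon(t;\Theta)$ is the infimum of all $\eta$ for which some estimator $T$ satisfies
$$
P_{\theta,\varepsilon}\big(d(T,\tau(\theta))>\eta\big)\le e^{-t}\qquad\text{for all }\theta\in\Theta .
$$
We measure the non-adaptive difficulty of $\Theta$ by $\rho_\varepsilon(\Theta):=Q_\varepsilon(1;\Theta)$.

An adaptation problem consists of classes $\Theta_\lambda\subset\Theta$ and desired risks $r_\lambda$ with $r_*:=\inf_\lambda r_\lambda>0$. For a fixed $q\ge1$, its value is
$$
\mathcal R_\varepsilon:=\inf_T\ \sup_\lambda\ \sup_{\theta\in\Theta_\lambda}\ r_\lambda^{-1}\big(\mathbb E_{\theta,\varepsilon}\,d(T,\tau(\theta))^q\big)^{1/q}.
$$
Minimax adaptation is the case where $r_\lambda$ is the minimax risk of $\Theta_\lambda$. Oracle inequalities are the case where the classes are single points.

Section 2 determines $Q_\varepsilon(t;\Theta)$ for all $t$ in terms of $\rho$ and a bound for two hypotheses. Its main step is to add independent noise to the data many times and to apply a minimax estimator to each perturbed copy. With probability $1-e^{-t}$, one of the first $O(e^t)$ results is accurate, whatever the dimension. Pairwise tests then find a result close to that one.

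Section 3 combines this with Lepski's method and determines $\mathcal R_\varepsilon$ (Theorem 3.4). For symmetric convex classes $\Theta_0\subset\dots\subset\Theta_N$, a linear inverse problem and any norm, the answer is explicit. Among estimators that are rate-optimal on $\Theta_0$, the best risk on $\Theta_\mu$ has the order
$$
\rho_\mu+\omega_\mu\Big(\varepsilon\sqrt{1+\log(\rho_\mu/\rho_0)}\Big),
$$
where $\rho_\mu=\rho_\varepsilon(\Theta_\mu)$ and $\omega_\mu$ is the modulus of continuity over $\Theta_\mu$. One estimator attains this order for all $\mu$. We then treat density models and model (1.1). Most proofs are in the appendix.

For real-valued linear functionals over convex classes, results of this kind are known. The quantiles are due to Donoho (1994) and Juditsky and Nemirovski (2009), and the price of adaptation to Cai and Low (2005a). Cai and Low (2005b) relate adaptation to error probabilities. These works use the near-optimality of affine estimators, which fails for general vector-valued targets. For general norms, the closest work we know is Juditsky and Nemirovski (2022); see also Goldenshluger (2009). They aggregate estimators over unions of convex sets by tests, starting from estimators that already have the required confidence, and their bounds depend logarithmically on the number of classes. Ma, Verchand and Samworth (2024) develop lower bounds for minimax quantiles and match them in a range of examples.

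Our selection by tests comes from Le Cam (1973) and Birgé (2006). The reverse hypercontractive inequality is due to Borell (1982), and Liu, van Handel and Verdú (2020) used it to prove converses in information theory. To our knowledge, its use for constructing estimators and the resulting characterizations are new.

The results have three limits. They take the non-adaptive quantity $\rho$ as given and do not compute it. Without convexity, they lose a constant factor in the noise level. Finally, we make no claim about computational cost.

## 2 Minimax

The following quantities measure how hard it is to separate two hypotheses. A supremum over the empty set is zero.

**Definition 2.1.** For $\Gamma,\Gamma'\subset\Theta$, let
$$
\beta_\varepsilon(\Gamma,\Gamma'):=\sup_{\pi,\pi'}\int\min\Big(\sum_\theta\pi(\theta)\,dP_{\theta,\varepsilon},\ \sum_\theta\pi'(\theta)\,dP_{\theta,\varepsilon}\Big).
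$$
Here $\pi$ and $\pi'$ are finitely supported non-negative measures on $\Gamma$ and $\Gamma'$ whose masses add up to one. For $\Theta',\Theta''\subset\Theta$, let
$$
\begin{aligned}
\Omega_\varepsilon(t;\Theta',\Theta'')&:=\sup\big\{\operatorname{dist}(\tau(\Gamma),\tau(\Gamma')):\ \Gamma\subset\Theta',\ \Gamma'\subset\Theta'',\ \beta_\varepsilon(\Gamma,\Gamma')>e^{-t}\big\},\\
\omega(\delta;\Theta',\Theta'')&:=\sup\big\{d(\tau(\theta),\tau(\theta')):\ \theta\in\Theta',\ \theta'\in\Theta'',\ \|m(\theta)-m(\theta')\|\le\delta\big\}.
\end{aligned}
$$
We omit the sets from the notation when both equal $\Theta$.

Thus $\beta$ is the largest Bayes error in testing $\Gamma$ against $\Gamma'$, and $\Omega$ is the best bound that Le Cam's method can give with two mixtures. The two-point modulus $\omega$ is deterministic. We shall see that it suffices in the following situation.

**Assumption 2.2.** The set $\Theta$ and all classes are convex subsets of a vector space. The maps $m$ and $\tau$ are affine, and $d$ is induced by a seminorm on a vector space $E$.

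This covers every linear inverse problem with known operator and convex constraints. Under Assumption 2.2 we have, for $a\ge1$ and $\Theta'\subset\Theta''$,
$$
\omega(a\delta;\Theta',\Theta'')\le a\,\omega(\delta;\Theta',\Theta''),\qquad \rho_{a\varepsilon}(\Theta')\le a\,\rho_\varepsilon(\Theta'). \tag{2.1}
$$
For the first inequality, replace $\theta'$ by $\theta+(\theta'-\theta)/a$. For the second, fix $\theta_0\in\Theta'$. If $Y$ has level $a\varepsilon$, then $m(\theta_0)+(Y-m(\theta_0))/a$ is an observation of $\theta_0+(\theta-\theta_0)/a$ at level $\varepsilon$.

The lower bounds are classical.

**Theorem 2.3.** *For every $t\ge1$,*
$$
Q_\varepsilon(t;\Theta)\ge\max\{\rho_\varepsilon(\Theta),\tfrac12\Omega_\varepsilon(t)\}.
$$
*Under Assumption 2.2, also $Q_\varepsilon(t;\Theta)\ge\frac18\,\omega(\varepsilon\sqrt t)$.*

The matching upper bounds rest on the next lemma, in which $\zeta$ is an independent copy of $\xi$.

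**Lemma 2.4.** *Let $\phi$ be measurable with values in $[0,1]$, and put $\bar\phi(y):=\mathbb E\,\phi(y+\sqrt3\,\varepsilon\zeta)$. Then*
$$
\mathbb E_{\theta,\varepsilon}\big[1/\bar\phi(Y)\big]\le\big(\mathbb E_{\theta,2\varepsilon}\,\phi(Y)\big)^{-2}.
$$

Suppose that $\phi$ indicates the success of an estimator. The left side is then the expected number of times that noise must be added to the same data before the first success. It is bounded although the data are never renewed. This allows us to prescribe a different confidence level on each of a sequence of sets. We write
$$
\Gamma[x,\eta]:=\{\theta\in\Gamma:\ d(\tau(\theta),x)\le\eta\}.
$$

**Proposition 2.5.** *Let $\Gamma_1\supset\Gamma_2\supset\cdots$ be subsets of $\Theta$, let $\eta>\rho_{4\varepsilon}(\Gamma_1)$ and let $D>0$. Suppose that, for all integers $t\ge1$,*
$$
\beta_{2\varepsilon}\big(\Gamma_t[x,\eta],\Gamma_1[y,\eta]\big)\le e^{-6t}\qquad\text{whenever }d(x,y)>D. \tag{2.2}
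$$
*Then there is an estimator $T$ such that, for all integers $t\ge1$ and all $\theta\in\Gamma_t$,*
$$
P_{\theta,\varepsilon}\big(d(T,\tau(\theta))>D+\eta\big)\le e^{-t}.
$$

Condition (2.2) involves only hypotheses whose targets lie in two small balls. Under Assumption 2.2 these hypotheses are convex, and testing them is no harder than testing their closest points.

**Theorem 2.6.** *For every $t\ge1$,*
$$
Q_\varepsilon(t;\Theta)\le3\rho_{4\varepsilon}(\Theta)+\Omega_{42\varepsilon}(t).
$$
*Under Assumption 2.2,*
$$
Q_\varepsilon(t;\Theta)\le12\rho_\varepsilon(\Theta)+20\,\omega(\varepsilon\sqrt t).
$$

The minimax error may be governed by entropy or by other effects involving many hypotheses. The additional cost of high confidence is always governed by two. In the convex case one estimator works for all $t$.

**Corollary 2.7.** *Grant Assumption 2.2 and let $0<\rho_\varepsilon(\Theta)<\infty$. There are a universal constant $C$ and an estimator $T$ such that, for all $t\ge1$ and $\theta\in\Theta$,*
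$$
P_{\theta,\varepsilon}\Big(d(T,\tau(\theta))>C\{\rho_\varepsilon(\Theta)+\omega(\varepsilon\sqrt t)\}\Big)\le e^{-t}.
$$
*For every $q\ge1$, the minimax $L^q$-risk is within universal constants of $\rho_\varepsilon(\Theta)+\omega(\varepsilon\sqrt q)$.*

Since $\omega(\varepsilon)\le8\rho_\varepsilon(\Theta)$, the quantity $\rho_\varepsilon(\Theta)$ is equivalent to the usual root mean square minimax risk in the convex case.

**Illustration 2.8.** Two points do not suffice for nonlinear targets. Let $\varepsilon=1$, $\Theta=\mathbb R^n$, $m(\theta)=\theta$ and $\tau(\theta)=\|\theta\|$. Then $\omega(\sqrt t)=\sqrt t$, and the estimator $(\|Y\|^2-n)_+^{1/2}$ shows that $\rho\le Cn^{1/4}$.

Take $\Gamma=\{0\}$ and the uniform prior on $\Gamma'=\{\pm(t/n)^{1/4}\}^n$, as in Ingster and Suslina (2003). The likelihood ratio has second moment $\cosh(\sqrt{t/n})^n\le e^{t/2}$. The argument of Lemma A.1(iv) gives $\Omega(t)\ge(nt)^{1/4}$ for $t\ge2$. For $1\ll t\ll n$, this is of larger order than $\rho+\omega(\sqrt t)$.

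## 3 Adaptation

We first recall the selection rule of Lepski (1990).

**Lemma 3.1.** *Let $S_0,S_1,\dots$ be points of $E$ and let $0\le D_0\le D_1\le\cdots$. Define*
$$
\hat k:=\min\{k:\ d(S_k,S_l)\le2D_l\ \text{ for all }l\ge k\},
$$
*with $\hat k:=0$ if the set is empty. If $d(S_l,x)\le D_l$ for all $l\ge k$, then $d(S_{\hat k},x)\le3D_k$.*

*Proof.* The index $k$ belongs to the defining set, so $\hat k\le k$. Hence $d(S_{\hat k},S_k)\le2D_k$. ∎

An arbitrary family of classes becomes nested when its members are sorted by their desired risks.

**Definition 3.2.** Let $\Theta(s):=\bigcup\{\Theta_\lambda:r_\lambda\le s\}$ and
$$
\mathcal B_\varepsilon:=\sup_{s\ge r_*}\frac{\rho_\varepsilon(\Theta(s))}{s}\;+\sup_{r_*\le s\le s'}\frac{\Omega_\varepsilon\big(1+\log(s'/s);\,\Theta(s),\Theta(s')\big)}{s'} .
$$
Put also $s_k:=e^kr_*$ for $k\ge0$, and $\bar q:=\lceil q\rceil+1$.

The first term asks whether accuracy $s$ is possible when it is known that $\theta\in\Theta(s)$. The second asks whether a parameter promised accuracy $s$ can be confused, with probability of order $s/s'$, with a distant parameter promised accuracy $s'$.

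**Proposition 3.3.** *Let $K,K'>0$. Suppose that, for all $0\le j\le k$, we have $\rho_{4\varepsilon}(\Theta(s_k))<Ks_k$ and*
$$
\beta_{2\varepsilon}\big(\Theta(s_j)[x,Ks_k],\ \Theta(s_k)[y,Ks_k]\big)\le e^{-6\bar q(1+k-j)}\qquad\text{whenever }d(x,y)>K's_k. \tag{3.1}
$$
*Then $\mathcal R_\varepsilon\le C(K+K')$ for a universal constant $C$.*

We can now state the main result. It makes no assumption on the classes, on $m$ or on $\tau$.

**Theorem 3.4.** *There is a constant $C$, depending only on $q$, such that every adaptation problem in model (1.2) satisfies*
$$
\tfrac1{112}\,\mathcal B_{\varepsilon/17}\ \le\ \mathcal R_\varepsilon\ \le\ C\,\mathcal B_{C\varepsilon}.
$$

*Proof of the upper bound.* Let $c:=12\sqrt{6\bar q}$ and $b>\mathcal B_{c\varepsilon}$. Take $K=b$ and $K'=3b$. The targets of the two sets in (3.1) are more than $bs_k$ apart. By Lemma A.1(ii),
$$
bs_k\ge\Omega_{c\varepsilon}\big(1+k-j;\Theta(s_j),\Theta(s_k)\big)\ge\Omega_{2\varepsilon}\big(6\bar q(1+k-j);\Theta(s_j),\Theta(s_k)\big).
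$$
Hence (3.1) holds, and Proposition 3.3 applies. The lower bound is proved in the appendix. ∎

Suppose that the desired risks depend on $\varepsilon$ and grow by at most a fixed factor when $\varepsilon$ increases by a factor of at most two. The theorem then says that they are attainable up to a constant as $\varepsilon\to0$ *if and only if* $\mathcal B_\varepsilon$ stays bounded.

Two further consequences hold up to constant factors in the risk and the noise level. Attainability does not depend on $q$. Moreover, a family admits an adaptive estimator as soon as all pairs $\Theta(s),\Theta(s')$ do so with a common constant. The number of scales plays no role.

For nested convex classes the mixtures disappear, and so does the change of noise level.

**Theorem 3.5.** *Grant Assumption 2.2. Let $\Theta_0\subset\dots\subset\Theta_N$ and $0<r_0\le\dots\le r_N$. Up to constants depending only on $q$,*
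$$
\mathcal R_\varepsilon\ \asymp\ \max_\mu\frac{\rho_\varepsilon(\Theta_\mu)}{r_\mu}\;+\;\max_{\lambda\le\mu}\frac{\omega\big(\varepsilon\sqrt{1+\log(r_\mu/r_\lambda)};\,\Theta_\lambda,\Theta_\mu\big)}{r_\mu}. \tag{3.2}
$$

For symmetric classes there is a best adaptive rate.

**Corollary 3.6.** *In Theorem 3.5, let $m$ and $\tau$ be linear and the classes symmetric about $0$. Suppose that $\rho_\mu:=\rho_\varepsilon(\Theta_\mu)\in(0,\infty)$. Put $\omega_\mu(\delta):=\omega(\delta;\Theta_\mu,\Theta_\mu)$ and*
$$
r_\mu^*:=\rho_\mu+\omega_\mu\Big(\varepsilon\sqrt{1+\log(\rho_\mu/\rho_0)}\Big).
$$

*(i) One estimator has $L^q$-risk at most $Cr^*_\mu$ on $\Theta_\mu$ for every $\mu$.*

*(ii) If an estimator has $L^q$-risk at most $L\rho_0$ on $\Theta_0$, where $L\ge1$, then its maximal risk on each $\Theta_\mu$ is at least $r_\mu^*/(CL)$.*

*The constant $C$ depends only on $q$.*

By Theorems 2.3 and 2.6, $r_\mu^*$ is equivalent to the minimax quantile of $\Theta_\mu$ at error probability $\rho_0/(e\rho_\mu)$. In this sense the price of adaptation equals the price of confidence. It never exceeds a factor of order $\sqrt{1+\log(\rho_\mu/\rho_0)}$.

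**Illustration 3.7.** Suppose that $\rho_\mu\asymp\varepsilon^{u_\mu}$ and $\omega_\mu(\delta)\asymp\delta^{v_\mu}$, with $u_\mu<u_0$ for $\mu\ge1$. Necessarily $v_\mu\ge u_\mu$. For $\mu\ge1$ we obtain
$$
r_\mu^*\asymp
\begin{cases}
\varepsilon^{u_\mu}&\text{if }v_\mu>u_\mu,\\[2pt]
\big(\varepsilon\sqrt{|\log\varepsilon|}\big)^{u_\mu}&\text{if }v_\mu=u_\mu.
\end{cases}
$$
No other behaviour is possible, whatever the operator and the norm. The first case contains Sobolev classes under quadratic loss. The second contains estimation at a point, and the problems with exponentially decaying coefficients and singular values considered by Tsybakov (2000).

The convex results extend to sampling from bounded densities. This includes circular deconvolution with a known, bounded error density, under any norm.

**Theorem 3.8.** *Let $\Theta_0\subset\dots\subset\Theta_N=\Theta$ be convex sets of densities with respect to a probability measure $P_0$. Assume that the densities are bounded by $M$ and that $1\in\Theta_0$. Let $\tau$ be affine with values in a separable normed space.*

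*Define $Q_n$, $\rho_n$ and $\mathcal R_n$ for a sample of size $n$, and define $\omega$ with the distance of $L^2(P_0)$. Let $\mathcal B_n$ be the right side of (3.2) with $\varepsilon=n^{-1/2}$ and $\rho_n$ in place of $\rho_\varepsilon$. Then, for $t\ge1$,*
$$
C^{-1}Q_{2n}(t;\Theta)\le\rho_n(\Theta)+\omega\big(\sqrt{t/n}\big)\le C\,Q_n(t;\Theta),\qquad C^{-1}\mathcal R_{2n}\le\mathcal B_n\le C\,\mathcal R_n,
$$
*where $C$ depends only on $M$ and $q$.*

We finally return to model (1.1). Theorem 3.4 applies to it for arbitrary families of signal and operator classes. The model is bilinear, so Assumption 2.2 fails. For a fixed class of mutually comparable operators there is nevertheless an explicit answer.

**Assumption 3.9.** The loss is the norm $\|\cdot\|_E$ of a separable normed space $E\subset H$. The sets $\mathcal F_0\subset\dots\subset\mathcal F_N\subset E$ are convex and symmetric. The set $\mathcal A$ is a convex set of injective Hilbert–Schmidt operators. There is $\kappa\ge1$ such that, for all $A,A'\in\mathcal A$, the operator $A'^{-1}A$ maps $E$ into $E$ with norm at most $\kappa$, and maps each $\mathcal F_\mu$ into $\kappa\mathcal F_\mu$.

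Fix $A_0\in\mathcal A$. Let $\rho_\mu(\nu,\sigma)$ be the value of $\rho$ for $\Theta_\mu:=\mathcal F_\mu\times\mathcal A$, and let
$$
w_\mu(\delta):=\sup\{\|h\|_E:\ h\in\mathcal F_\mu,\ \|A_0h\|_G\le\delta\}.
$$
This is the modulus of the problem with known operator $A_0$.

**Theorem 3.10.** *Grant Assumption 3.9. For $0<r_0\le\dots\le r_N$, put*
$$
\mathcal B(\nu,\sigma):=\max_\mu\ r_\mu^{-1}\Big\{\rho_\mu(\nu,\sigma)+w_\mu\Big(\sqrt{\nu\,\big(1+\log(r_\mu/r_0)\big)}\Big)\Big\}.
$$
*For all $\nu,\sigma>0$, the value $\mathcal R(\nu,\sigma)$ of the adaptation problem satisfies*
$$
C^{-1}\mathcal B(\nu,\sigma)\le\mathcal R(\nu,\sigma)\le C\,\mathcal B(16\nu,16\sigma),
$$
*where $C$ depends only on $q$ and $\kappa$.*

The noise in the operator thus acts only through the non-adaptive risks. It creates no obstruction to adaptation of its own, even when $\sigma\gg\nu$.

**Illustration 3.11.** Let $E=H=G=\ell^2$, and consider the balls $\{f:\sum_jj^{2p}f_j^2\le1\}$. Here $p$ runs through a finite grid, of any size, in a compact subset of $(0,\infty)$. Let $A_0$ be diagonal with positive entries $a_j$.

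The diagonal operators with entries in $[a_j/\sqrt\kappa,\,a_j\sqrt\kappa]$ form the class of Johannes and Schwarz (2012), and they satisfy Assumption 3.9. So does, with $\kappa=3$, every convex set of operators $A_0(I+B)$ that contains $A_0$ and in which $B$ has norm at most $1/2$ on $\ell^2$ and on the Sobolev spaces considered.

The risk $\rho_p(\nu,\sigma)$ is at least the risk for known $A_0$. For small $\nu$ and $\delta$, the classical rates and Corollary 2.7 give the following.

**[m]** If $a_j=j^{-b}$ with $b>1/2$, then $\rho_p\gtrsim\nu^{p/(2p+2b+1)}$, while $w_p(\delta)\le\delta^{p/(p+b)}$.

**[s]** If $a_j^2=\exp(-j^{2b})$ with $b>0$, then $\rho_p\gtrsim|\log\nu|^{-p/(2b)}$, while $w_p(\delta)\lesssim|\log\delta|^{-p/(2b)}$.

Take $r_p:=\rho_p(16\nu,16\sigma)\le1$. The logarithm in $\mathcal B$ is $O(|\log\nu|)$, so $\mathcal B(16\nu,16\sigma)$ is bounded in both cases. Hence one estimator attains all the rates $r_p$, for every $\sigma$ and each of these operator classes. This conclusion does not require knowing what the rates are.

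## A Proofs

We use a standard splitting device (Nemirovski, 2000). Let $\zeta_1,\dots,\zeta_k$ be independent copies of $\xi$ with average $\bar\zeta$. Then the $k$ variables $Y+\sqrt k\,\varepsilon(\zeta_i-\bar\zeta)$ are independent observations at level $\sqrt k\,\varepsilon$. The level can also be raised by adding noise. In particular $Q$, $\rho$, $\beta$ and $\Omega$ are non-decreasing in $\varepsilon$.

### A.1 Minimax theory (Section 2)

#### Lower risk bound

*Proof of Theorem 2.3.* The bound by $\rho_\varepsilon$ is trivial. Let $T$ have accuracy $\eta$ with error probability at most $e^{-t}$, and let $\operatorname{dist}(\tau(\Gamma),\tau(\Gamma'))>2\eta$. Decide for $\Gamma$ if $\operatorname{dist}(T,\tau(\Gamma))\le\eta$, and for $\Gamma'$ otherwise. Both errors are at most $e^{-t}$, so $\beta_\varepsilon(\Gamma,\Gamma')\le e^{-t}$. Hence $\Omega_\varepsilon(t)\le2\eta$.

Lemma A.1(iv) gives $\Omega_\varepsilon(t)\ge\omega(\varepsilon\sqrt t/4)$. Under Assumption 2.2 this is at least $\omega(\varepsilon\sqrt t)/4$, by (2.1). ∎

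#### Upper risk bound

*Proof of Lemma 2.4.* Put $\psi(z):=\phi(m(\theta)+2\varepsilon z)$ and $U_c\psi(x):=\mathbb E\,\psi(cx+\sqrt{1-c^2}\,\zeta)$. Then $\bar\phi(Y)=U_{1/2}\psi(\xi)$.

Borell's (1982) inequality states the following for the standard Gaussian measure in any finite dimension. If $\psi\ge0$, $b<a<1$ and $c^2\le(1-a)/(1-b)$, then $\|U_c\psi\|_b\ge\|\psi\|_a$. With $a=c=1/2$ and $b=-1$ it gives
$$
\mathbb E\big[1/U_{1/2}\psi\big]\le\big(\mathbb E\sqrt\psi\big)^{-2}\le(\mathbb E\psi)^{-2}.
$$
For infinitely many coordinates, apply this to the conditional expectation of $\psi$ given the first $n$. Conditioning commutes with $U_{1/2}$, so martingale convergence and Fatou's lemma finish the proof. ∎

*Proof of Proposition 2.5.* Split $Y$ into independent observations $Y'$ and $Y''$ at level $2\varepsilon$.

*Candidates.* Since $\eta>\rho_{4\varepsilon}(\Gamma_1)$, there is an estimator $T_0$ for level $4\varepsilon$ that has accuracy $\eta$ with probability at least $1-e^{-1}$ on $\Gamma_1$. Because the inequality is strict, we may assume that its values lie in a countable dense subset of $E$. Put
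$$
x_i:=T_0\big(Y'+2\sqrt3\,\varepsilon\zeta_i\big),\qquad i\ge1,
$$
using independent $\zeta_i$ and independent randomizations.

For $\theta\in\Gamma_1$, let $I$ be the first index with $d(x_I,\tau(\theta))\le\eta$. Given $Y'$, it is geometric. Apply Lemma 2.4 at level $2\varepsilon$ to the conditional success probability of $T_0$. This yields
$$
\mathbb E\,I\le(1-e^{-1})^{-2}<e. \tag{A.1}
$$

*Duels.* A player is a pair $(i,t)$ of positive integers with $i\le e^{t+2}$ and $\Gamma_t\ne\emptyset$. Two players $(i,t)$ and $(j,u)$ meet if $d(x_i,x_j)>D$. Label them so that $t\ge u$, breaking ties by the first index.

Their duel is decided by a test of $\Gamma_t[x_i,\eta]$ against $\Gamma_1[x_j,\eta]$ based on $Y''$. By (2.2) and Lemma A.1(i), we can choose it with both errors at most $e^{-6t}$. Only countably many tests can occur, and we fix them in advance.

A champion is a player who wins all its duels. Let $T$ be the candidate of the first champion in a fixed enumeration, or a fixed point if there is none.

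*Error.* Let $\theta\in\Gamma_t$. By (A.1), we have $I\le e^{t+2}$ except with probability $e^{-t-1}$. In that case $(I,t)$ is a player, and $\theta\in\Gamma_t[x_I,\eta]\subset\Gamma_1[x_I,\eta]$. The candidates are independent of $Y''$. Given the candidates, this player therefore loses some duel with probability at most
$$
\sum_{u\ge1}e^{u+2}\,e^{-6\max(t,u)}\le2e^{2-5t}\le\tfrac12e^{-t}.
$$
So $(I,t)$ is a champion with probability at least $1-e^{-t}$. Two champions cannot have met. On this event, therefore, $d(T,x_I)\le D$. ∎

*Proof of Theorem 2.6.* Take $\Gamma_u=\Theta$ for $u\le\lceil t\rceil$ and $\Gamma_u=\emptyset$ otherwise. Let $\eta>\rho_{4\varepsilon}(\Theta)$. By the definition of $\Omega$, condition (2.2) holds with $D=2\eta+\Omega_{2\varepsilon}(12t)$. Lemma A.1(ii) gives $\Omega_{2\varepsilon}(12t)\le\Omega_{42\varepsilon}(t)$, which proves the first claim.

Under Assumption 2.2, take $\delta=14\varepsilon\sqrt{\lceil t\rceil}$ and $D=2\eta+\omega(\delta)$. If $d(x,y)>D$, the sets $m(\Theta[x,\eta])$ and $m(\Theta[y,\eta])$ are convex and at least $\delta$ apart. Lemma A.1(iii) gives (2.2), since $196/32>6$. Thus
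$$
Q_\varepsilon(t;\Theta)\le3\rho_{4\varepsilon}(\Theta)+\omega(20\varepsilon\sqrt t),
$$
and (2.1) completes the proof. ∎

*Proof of Corollary 2.7.* For $k\ge0$, let $S_k$ have accuracy $D_k:=13\rho_\varepsilon(\Theta)+20\,\omega(\varepsilon\sqrt{k+1})$ with error probability at most $e^{-k-1}$. By Lemma 3.1, the estimator $T:=S_{\hat k}$ has accuracy $3D_k$ with error probability at most $\sum_{l\ge k}e^{-l-1}\le e^{-k}$. Taking $k=\lceil t\rceil$ and using (2.1) proves the first claim.

Put $W:=d(T,\tau(\theta))/[C\{\rho_\varepsilon(\Theta)+\omega(\varepsilon\sqrt q)\}]$. By (2.1), $P(W>\sqrt{t/q})\le e^{-t}$ for $t\ge q$. Hence, with $Z$ standard exponential,
$$
\mathbb EW^q\le1+\mathbb E(Z/q)^{q/2}\le2 .
$$
Conversely, Markov's inequality shows that the minimax $L^q$-risk is at least $Q_\varepsilon(q;\Theta)/e$. Now use Theorem 2.3. ∎

### A.2 Adaptive estimation (Section 3)

*Proof of Proposition 3.3.* Fix $k$. For $0\le j\le k$, set $\Gamma_t:=\Theta(s_j)$ when $\bar q(k-j)<t\le\bar q(k-j+1)$. For larger $t$, set $\Gamma_t:=\emptyset$. Then (3.1) implies (2.2) with $\eta=Ks_k$ and $D=K's_k$.

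Put $D_k:=(K+K')s_k$. Proposition 2.5 provides an estimator $S_k$ with
$$
P_{\theta,\varepsilon}\big(d(S_k,\tau(\theta))>D_k\big)\le e^{-\bar q(k-j+1)}\qquad\text{for all }j\le k,\ \theta\in\Theta(s_j).
$$
Let $T:=S_{\hat k}$ as in Lemma 3.1. For $\theta\in\Theta_\lambda$, let $j$ be minimal with $r_\lambda\le s_j$, so that $s_j\le er_\lambda$. For $k\ge j$, a union bound over $l\ge k$ gives
$$
P_{\theta,\varepsilon}\big(d(T,\tau(\theta))>3D_k\big)\le e^{-\bar q(k-j)}.
$$
Since $\bar q\ge q+1$, it follows that
$$
\mathbb E\,d(T,\tau(\theta))^q\le(3D_j)^q\Big(1+\sum_{i\ge0}e^{q(i+1)-\bar qi}\Big)\le(3D_j)^q(1+2e^q).\qquad∎
$$

*Proof of the lower bound in Theorem 3.4.* Let $a>\mathcal R_\varepsilon$. As $q\ge1$, some estimator $T$ satisfies
$$
P_{\theta,\varepsilon}\big(d(T,\tau(\theta))\ge x\big)\le as/x\qquad\text{for all }s,\ \theta\in\Theta(s),\ x>0. \tag{A.2}
$$
In particular $\rho_\varepsilon(\Theta(s))\le eas$.

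Let $s\le s'$, and let $\Gamma\subset\Theta(s)$ and $\Gamma'\subset\Theta(s')$ satisfy $\operatorname{dist}(\tau(\Gamma),\tau(\Gamma'))>2e^4as'$. Let $\phi$ be the test that rejects $\Gamma$ when $\operatorname{dist}(T,\tau(\Gamma))>e^4as'$. By (A.2), its level on $\Gamma$ is at most $\alpha:=e^{-4}s/s'$, and its power on $\Gamma'$ is at least $1-e^{-4}$.

Only one of the two errors decreases with $s/s'$. Lemma 2.4 lets us balance them. At level $\varepsilon/2$, reject $\Gamma$ when $\bar\phi(Y)>\sqrt\alpha$. On $\Gamma$, Markov's inequality bounds the error by $\sqrt\alpha$. On $\Gamma'$, the error is at most $\sqrt\alpha\,\mathbb E[1/\bar\phi(Y)]\le e\sqrt\alpha$. Therefore
$$
\beta_{\varepsilon/2}(\Gamma,\Gamma')\le\exp\big(-1-\tfrac12\log(s'/s)\big).
$$
By Lemma A.1(ii), the exponent doubles at level $\varepsilon/17$. Hence
$$
\Omega_{\varepsilon/17}\big(1+\log(s'/s);\Theta(s),\Theta(s')\big)\le2e^4as'.
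$$
It remains to note that $e+2e^4<112$. ∎

*Proof of Theorem 3.5.* For the lower bound, let $a$ and $T$ be as in (A.2). Then $\rho_\varepsilon(\Theta_\mu)\le ear_\mu$. Let $\lambda\le\mu$, and let $\theta\in\Theta_\lambda$ and $\theta'\in\Theta_\mu$ satisfy
$$
\|m(\theta)-m(\theta')\|^2\le\varepsilon^2\big(1+\log(r_\mu/r_\lambda)\big).
$$
Suppose that $\Delta:=d(\tau(\theta),\tau(\theta'))>8e\,ar_\mu$. The test that rejects $\theta$ when $d(T,\tau(\theta))\ge\Delta/2$ has errors $\alpha<r_\lambda/(4er_\mu)$ and $\alpha'<1/2$. Lemma A.1(iv) then gives
$$
\tfrac14<(1-\alpha')^2\le e\,(r_\mu/r_\lambda)\,\alpha<\tfrac14,
$$
which is impossible. Thus the second term in (3.2) is at most $8ea$. This argument does not use convexity.

For the upper bound, let $b$ exceed the right side of (3.2). Fix $j\le k$. Let $\lambda$ and $\mu$ be the largest indices with $r_\lambda\le s_j$ and $r_\mu\le s_k$. Then $\Theta(s_j)=\Theta_\lambda$ and $\Theta(s_k)=\Theta_\mu$, and (2.1) gives $\rho_{4\varepsilon}(\Theta_\mu)<4bs_k$. Moreover,
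$$
1+k-j\le1+\log\frac{r_\mu}{r_\lambda}+\log\frac{s_k}{r_\mu}\le\Big(1+\log\frac{r_\mu}{r_\lambda}\Big)\Big(\frac{s_k}{r_\mu}\Big)^2. \tag{A.3}
$$
Put $\delta:=14\varepsilon\sqrt{\bar q(1+k-j)}$. By (2.1) and (A.3), we have $\omega(\delta;\Theta_\lambda,\Theta_\mu)\le14\sqrt{\bar q}\,bs_k$.

Take $K=4b$ and $K'=(8+14\sqrt{\bar q})b$. The images under $m$ of the two sets in (3.1) are then convex and at least $\delta$ apart. Lemma A.1(iii) gives (3.1), and Proposition 3.3 applies. ∎

*Proof of Corollary 3.6.* Put $t_\mu:=1+\log(\rho_\mu/\rho_0)$.

(i) The sequence $r^*_\mu$ is non-decreasing. Theorem 2.3 and (2.1) give $\rho_\mu\le r^*_\mu\le(1+8\sqrt{t_\mu})\rho_\mu$. Hence $1+\log(r_\mu^*/r_\lambda^*)\le4t_\mu$ for $\lambda\le\mu$. By (2.1), the right side of (3.2) is at most $3$ for $r=r^*$.

(ii) Let $R$ be the maximal risk on $\Theta_\mu$, so that $R\ge\rho_\mu/e$. Apply the lower bound of Theorem 3.5 to the two classes $\Theta_0$ and $\Theta_\mu$, with desired risks $L\rho_0$ and $eLR\ge L\rho_\mu$. It gives $\omega(\varepsilon\sqrt{t_\mu};\Theta_0,\Theta_\mu)\le CLR$.

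Finally, $0\in\Theta_0$, and $(\theta-\theta')/2\in\Theta_\mu$ whenever $\theta,\theta'\in\Theta_\mu$. Therefore $\omega_\mu(\delta)\le2\,\omega(\delta;\Theta_0,\Theta_\mu)$. ∎

*Proof of Theorem 3.8.* The convex parts of Theorems 2.3 and 2.6, and Theorem 3.5, used the Gaussian model in three places: the candidates, the duels and the two-point bounds. We replace each of them. For the upper bounds, $n$ observations produce the candidates and $n$ others decide the duels.

*Candidates.* Let $\gamma:=1/(3M+1)$. Keep each observation independently with probability $\gamma$, and otherwise replace it by a draw from $P_0$. The result is a sample from the law $\bar P$ with density $\bar\theta=\gamma\theta+1-\gamma$. This density belongs to every class that contains $\theta$, and
$$
\tau(\theta)=\tau(1)+\gamma^{-1}\big(\tau(\bar\theta)-\tau(1)\big).
$$
For any $\eta>\rho_n/\gamma$, we thus obtain a candidate of accuracy $\eta$ with probability at least $1-e^{-1}$. Repeat the replacement independently to obtain $x_1,x_2,\dots$

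Since $\bar\theta\le\frac43(1-\gamma)$, the replacement kernel $V$ satisfies $V(x,\cdot)\ge\frac34\bar P$. Hence $V=V'U$, where $U\phi:=\frac14\phi+\frac34\int\phi\,d\bar P$ and $V'$ is a Markov kernel that carries $\theta P_0$ to $\bar P$. For $\phi$ with values in $[0,1]$, Jensen's inequality and Lemma A.2 give
$$
\int\frac{d(\theta P_0)^n}{V^{\otimes n}\phi}\le\int\frac{d\bar P^n}{U^{\otimes n}\phi}\le\Big(\int\phi\,d\bar P^n\Big)^{-2}.
$$
So (A.1) holds.

*Duels.* Suppose that two convex sets of densities satisfy $\int\sqrt{\theta\theta'}\,dP_0\le a$ for all pairs. Then they can be tested from $n$ observations with both errors at most $a^n$ (Le Cam, 1986, Chapter 16). For densities bounded by $M$,
$$
\int\sqrt{\theta\theta'}\,dP_0\le1-\|\theta-\theta'\|_2^2/(8M).
$$
Thus the bound of Lemma A.1(iii) holds for convex hypotheses with $\varepsilon^2=M/n$.

*Two-point bounds.* Replace $\theta$ and $\theta'$ by $(1+\theta)/2$ and $(1+\theta')/2$. This preserves the classes and halves the distance between the targets. The likelihood ratio of the new samples has second moment at most $\exp(n\|\theta-\theta'\|_2^2)$. So Lemma A.1(iv) applies to the new pair with $\varepsilon^2=1/n$ and $\delta=\|\theta-\theta'\|_2$.

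The first inequality in (2.1) remains valid and absorbs the new constants. ∎

*Proof of Theorem 3.10.* For the lower bound, apply the first part of the proof of Theorem 3.5 to the pairs $(0,A_0)\in\Theta_0$ and $(h,A_0)\in\Theta_\mu$.

For the upper bound, let $b>\mathcal B(16\nu,16\sigma)$ and $K=b$. Choose $j,k,\lambda,\mu$ as in (A.3). Put $\eta:=bs_k$ and $\delta:=14\sqrt{\bar q(1+k-j)}$. The condition on $\rho$ in Proposition 3.3 holds. By Lemma A.1(iii), it suffices to prove the following claim. If the convex hulls of $m(\Theta_\lambda[x,\eta])$ and $m(\Theta_\mu[y,\eta])$ are less than $\delta$ apart, then $\|x-y\|_E\le Cbs_k$.

Consider a convex combination of points $m(f_i,A_i)$ of the first set, with weights $\pi_i$. It equals $m(f,A)$, where
$$
A=\sum_i\pi_iA_i\in\mathcal A,\qquad f=\sum_i\pi_iA^{-1}A_if_i\in\kappa\mathcal F_\lambda .
$$
Since $f-x=\sum_i\pi_iA^{-1}A_i(f_i-x)$, we also have $\|f-x\|_E\le\kappa\eta$. The same holds for the second set. We thus obtain $(f,A)\in\kappa\mathcal F_\lambda\times\mathcal A$ and $(f',A')\in\kappa\mathcal F_\mu\times\mathcal A$ with
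$$
\|Af-A'f'\|_G\le\delta\sqrt\nu,\qquad\|A-A'\|_{\mathrm{HS}}\le\delta\sqrt\sigma,\qquad\|x-y\|_E\le2\kappa\eta+\|f-f'\|_E .
$$

We bound $f-f'$ in two parts. First, $h:=A_0^{-1}(A'f'-Af)$ belongs to $2\kappa^2\mathcal F_\mu$. Hence
$$
\|h\|_E\le2\kappa^2w_\mu(\delta\sqrt\nu).
$$
Second, let $A'':=A+(A'-A)/(4\delta)\in\mathcal A$ and $f'':=A''^{-1}Af\in\kappa^2\mathcal F_\lambda$. The parameters $(f/\kappa^2,A)$ and $(f''/\kappa^2,A'')$ both lie in the smaller class $\Theta_\lambda$, and their means are at most $1/4$ apart. Lemma A.1(iv) and Theorem 2.3 give
$$
\|f-f''\|_E\le2\kappa^2\rho_\lambda(\nu,\sigma)\le2\kappa^2bs_j .
$$
Now $A'(f'-f)=A_0h+4\delta A''(f''-f)$, so
$$
\|f'-f\|_E\le2\kappa^3w_\mu(\delta\sqrt\nu)+8\kappa^3b\,\delta s_j .
$$
We have $w_\mu(a\,\cdot)\le a\,w_\mu(\cdot)$ for $a\ge1$. Together with (A.3) and $r_\lambda\ge r_0$, this gives $w_\mu(\delta\sqrt\nu)\le14\sqrt{\bar q}\,bs_k$. Also $\delta s_j\le14\sqrt{\bar q}\,s_k$, because $\sqrt{1+u}\le e^u$ for $u\ge0$. Hence (3.1) holds with $K'=142\kappa^3\sqrt{\bar q}\,b$. ∎

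### A.3 Auxiliary results

**Lemma A.1.** *Let $\Gamma,\Gamma'\subset\Theta$.*

*(i) The smallest possible maximal error of a test between $\Gamma$ and $\Gamma'$ is $\beta_\varepsilon(\Gamma,\Gamma')$, and it is attained.*

*(ii) Let $a,t\ge1$. If $\beta_{6\sqrt a\,\varepsilon}(\Gamma,\Gamma')\le e^{-t}$, then $\beta_\varepsilon(\Gamma,\Gamma')\le e^{-at}$. Consequently $\Omega_\varepsilon(at;\cdot,\cdot)\le\Omega_{6\sqrt a\,\varepsilon}(t;\cdot,\cdot)$.*

*(iii) If the convex hulls of $m(\Gamma)$ and $m(\Gamma')$ are at least $\delta>0$ apart, then $\beta_\varepsilon(\Gamma,\Gamma')\le\exp(-\delta^2/(8\varepsilon^2))$.*

*(iv) Let $\|m(\theta)-m(\theta')\|\le\delta$. A test with error $\alpha$ under $\theta$ and error $\alpha'$ under $\theta'$ satisfies $(1-\alpha')^2\le e^{\delta^2/\varepsilon^2}\alpha$. In particular, if $t\ge1$ and $\delta\le\varepsilon\sqrt t/4$, then $\beta_\varepsilon(\{\theta\},\{\theta'\})>e^{-t}$.*

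*Proof.* (i) This is the Kraft–Le Cam theorem. All the laws are dominated by the law of $\varepsilon\xi$. The tests form a weak-star compact convex subset of the corresponding space $L^\infty$, and each error probability is affine and continuous on it. The minimax theorem proves the claim for finite hypotheses. The finite intersection property extends it to arbitrary ones.

(ii) Choose an odd $k\in[28a,30a]$ and split $Y$ into $k$ independent observations at level $6\sqrt a\,\varepsilon$. Apply the test from (i) to each and take the majority. By Chernoff's bound, both errors are at most $\{4e^{-t}(1-e^{-t})\}^{k/2}$. For $t\ge1$, the expression in braces is at most $e^{-t/14}$.

(iii) Let $v$ be the point of smallest norm in the closure of the difference of the two hulls. The values of $\langle v/\|v\|,\cdot\rangle$ on the two hulls are separated by a gap of at least $\delta$. Threshold the corresponding linear statistic at the middle of the gap.

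(iv) The likelihood ratio has second moment at most $e^{\delta^2/\varepsilon^2}$ under $\theta$. The first claim is therefore the Cauchy–Schwarz inequality. The second follows from (i) and from $(1-e^{-1})^2>e^{-15/16}$. ∎

The last lemma is a special case of the reverse hypercontractive inequality of Mossel, Oleszkiewicz and Sen (2013). We include a direct proof.

**Lemma A.2.** *Let $P$ be a probability measure and $U\phi:=\frac14\phi+\frac34\int\phi\,dP$. Every bounded measurable $\phi\ge0$ on the $n$-fold product satisfies*
$$
\int\frac{dP^n}{U^{\otimes n}\phi}\le\Big(\int\sqrt\phi\,dP^n\Big)^{-2}.
$$

*Proof.* Let $n=1$. By homogeneity we may write $\phi=u^2$ with $u\ge0$ and $\int u\,dP=1$. Put $v:=\int u^2\,dP\ge1$ and $z:=U\phi=(u^2+3v)/4$. From $(u+\sqrt v)^2\le\frac43(u^2+3v)$ we get $(z-v)^2/z\le\frac13(u-\sqrt v)^2$. Since $\int z\,dP=v$,
$$
\int\frac{dP}z=\frac1v+\frac1{v^2}\int\frac{(z-v)^2}z\,dP\le\frac1v+\frac{2(v-\sqrt v)}{3v^2}\le\frac{2v-1}{v^2}\le1 .
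$$
In other words, $\|U\phi\|_{-1}\ge\|\phi\|_{1/2}$.

For the induction step, let $U_1$ act on the first coordinate $x$ and $U_2$ on the remaining coordinates $y$. The functional $\|\cdot\|_{1/2}$ is concave on non-negative functions. Therefore
$$
\|U_1U_2\phi\|_{-1}\ge\big\|\,\|U_2\phi\|_{1/2,x}\big\|_{-1,y}\ge\big\|U_2\|\phi\|_{1/2,x}\big\|_{-1,y}\ge\|\phi\|_{1/2}.\qquad∎
$$
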